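\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title{The Bellman--Held--Karp algorithm is optimal\\ among all monotone circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every circuit that calculates the optimal value of the directed Traveling Salesperson Problem on $N$ cities, and whose gates are \emph{arbitrary nondecreasing functions} of two real arguments, has at least $2^N/N^{O(1)}$ gates. The dynamic program of Bellman, Held and Karp is therefore optimal, up to a polynomial factor, over every set of monotone binary operations. Jerrum and Snir proved this in 1982 for the two operations $\min$ and $+$.

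The proof rests on a decomposition lemma for monotone circuits that loses only a polynomial factor. The same lemma shows that Minimum Weight Dominating Set needs $3^k/k^{O(1)}$ gates on graphs of pathwidth $k$ and $4^k/k^{O(1)}$ gates on graphs of treewidth $k$, and both bases are optimal. It also shows that $(\min,+)$ circuits quasi-polynomially simulate all monotone circuits on every set partition problem. Weights play an essential role: our $2^N/N^{O(1)}$ bound also holds for the assignment problem, whereas we construct monotone Boolean circuits of size $O(1.682^N)$ for unweighted bipartite perfect matching.
\end{abstract}

\section{Introduction}

When a long-standing running time is finally improved, one would like to know which ingredient of the new algorithm was indispensable. A lower bound in a restricted model can answer this, and the answer is more convincing the more the model allows.

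The Traveling Salesperson Problem (TSP) is a central test case. For over sixty years the best algorithm for $N$ cities was the $O(N^22^N)$ dynamic program of Bellman, Held and Karp~\cite{Bel62,HK62}. Bj\"orklund~\cite{Bjo14} broke the $2^N$ barrier for undirected Hamiltonicity using determinants. Very recently, Jabal Ameli, Mohrin, Nederlof and Wang~\cite{JMNW26} solved the weighted directed problem in randomized time $2^{o(N)}$, up to a factor polynomial in the input length. Both algorithms depend on algebraic cancellation. We show that no circuit made of order-preserving operations, however complicated these are, achieves any exponential improvement over Bellman--Held--Karp.

\paragraph{Tropical circuits.}
The usual model of pure dynamic programming is the \emph{tropical circuit}, whose gates are $\min$ and $+$; see Jukna's book~\cite{Juk23}. Jerrum and Snir~\cite{JS82} proved that Bellman--Held--Karp is essentially optimal in this model.

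Such a bound can be fragile. Jukna and Seiwert showed that the minimum spanning tree problem needs tropical circuits of size $2^{\Omega(\sqrt N)}$~\cite{JS19}, but that $O(N^3)$ gates suffice once $\max$ is allowed too~\cite{JS20}. A $\max$ gate cancels nothing. So a tropical lower bound does not by itself show that cancellation is needed.

\paragraph{Monotone circuits.}
We allow every gate to be an arbitrary function $\mathbb{R}^2\to\mathbb{R}$ that is nondecreasing in both arguments. This includes $\min$, $\max$, $+$, multiplication of nonnegative numbers, rounding, thresholding and soft minima. Gates need not be continuous or even computable. These are the monotone real circuits of Pudl\'ak~\cite{Pud97}, with weights as inputs.

Exponential lower bounds in this model are known for Boolean functions~\cite{Pud97,HC99,GGKS20}. For the matching problem, Razborov~\cite{Raz85} proved a superpolynomial bound for monotone Boolean circuits, and Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25} raised it to $2^{N^{1/3-o(1)}}$. Closest to our work, Hertrich and Stargalla~\cite{HS26} extended tropical circuits by scalar multiplication gates and proved a $2^{\Omega(N)}$ bound for weighted bipartite perfect matching. None of these results gives the optimal base of the exponent.

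\paragraph{Problems parameterized by treewidth.}
Korhonen~\cite{Kor21} proved tropical lower bounds for Maximum Weight Independent Set in terms of treewidth. Kluk and Nederlof~\cite{KN25}, whose paper is our starting point, obtained the optimal bound $\Omega(2^k)$ for that problem on graphs of pathwidth $k$, and $2^{\Omega(k\log\log k)}$ for TSP and Directed Spanning Tree.

They close with three questions. The first concerns the rectangle cover number of the matrix of Raz and Spieker~\cite{RS95}, and has been settled by Zhang~\cite{Zha26}. The second asks for a $3^k$ lower bound for Dominating Set. The third, which they single out as more ambitious, asks for lower bounds of this kind in more expressive circuit models. This paper addresses the last two.

\paragraph{Our results.}
As is customary for tropical circuits, a circuit \emph{calculates} a function if it returns the right value on all nonnegative real weights. Section~\ref{sec:prel} has the full definitions.

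\subparagraph{Traveling Salesperson Problem.}
Given weights $w_{u,v}$ for $u,v\in[N]$, let $DTSP_N$ be the minimum weight of a directed Hamiltonian cycle on $[N]$. Let $AP_N$ be the value of the assignment problem, that is, the minimum of $\sum_u w_{u,\sigma(u)}$ over all permutations $\sigma$.

\begin{theorem}\label{thm:tsp}
Every monotone circuit calculating $DTSP_N$ or $AP_N$ has $\Omega(2^N/N^{3.5})$ gates.

Moreover, there is an absolute constant $c$ with the following property. The same bound holds for every monotone circuit of depth $d$ that, for a single integer $T\ge 2^{cdN^2}$, decides whether the optimum exceeds $T$ on all integer weights in $[0,2T]$.
\end{theorem}

The subset dynamic programs match this up to a polynomial factor. For circuits of polynomial depth, the second part applies to weights with polynomially many bits. On such weights the algorithm of~\cite{JMNW26} runs in time $2^{o(N)}$.

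\subparagraph{Minimum Weight Dominating Set.}
For a graph $G$ with vertex weights, let $DS_G$ be the minimum weight of a dominating set. The standard dynamic program~\cite{AN02} gives tropical circuits of size $3^k|V(G)|^{O(1)}$ for pathwidth $k$ and $4^k|V(G)|^{O(1)}$ for treewidth $k$. We show that neither base can be lowered.

\begin{theorem}\label{thm:ds}
For every $k\ge1$ there are graphs $G$ and $H$ on $O(k^2)$ vertices such that:
\begin{enumerate}
\item $G$ has pathwidth at most $k$, and every monotone circuit calculating $DS_G$ has $\Omega(3^k/k^4)$ gates;
\item $H$ has treewidth at most $k$, and every monotone circuit calculating $DS_H$ has $\Omega(4^k/k^4)$ gates.
\end{enumerate}
\end{theorem}

The first part answers the second question of~\cite{KN25} up to a polynomial factor, and in a stronger model. The second part separates treewidth from pathwidth. Fast subset convolution, which subtracts, brings the unweighted problem down to $3^k$ on tree decompositions~\cite{RBR09}. By Theorem~\ref{thm:ds}, this speed-up has no monotone counterpart for general weights.

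\subparagraph{Set partition problems.}
Next we show that the exponential gain from $\max$ gates seen for spanning trees cannot occur for any set partition problem, whatever monotone gates are used.

\begin{theorem}\label{thm:sim}
Fix $m$ nonempty subsets of a universe of size $n\ge2$, some of which partition the universe. Suppose that a monotone circuit with $s$ gates calculates the minimum weight of such a partition from the weights of the subsets. Then a tropical circuit with $(smn)^{O(\log n)}$ gates does so too.
\end{theorem}

\subparagraph{Unweighted matching.}
A standard way to bound circuits for a weighted problem is to pass to its unweighted Boolean version. For the assignment problem this cannot yield Theorem~\ref{thm:tsp}, because the Boolean version is exponentially easier.

\begin{theorem}\label{thm:upper}
There are monotone Boolean circuits of size $O(1.682^N)$ that decide whether a bipartite graph with $N$ vertices on each side has a perfect matching.
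\end{theorem}

Both the subset dynamic program and Hall's condition give size $2^NN^{O(1)}$. We are not aware of an earlier monotone construction with base below $2$.

\subparagraph{Technique.}
Tropical lower bounds start by expanding the circuit into a polynomial. With general gates there is no such expansion, so we probe the circuit with weights that come from dual solutions.

For TSP, let the arc $(u,v)$ have weight $a_u+b_v$, where $a$ and $b$ are random. Then all tours tie. Keep the weights on one tour and make all other arcs expensive. At each gate, compare this input with the inputs obtained by raising a single $a_u$ or $b_v$. The comparison assigns to each gate a set of coordinates, which takes the place of the support of a monomial. We show that at a suitable gate these sets split the tour in a balanced way. We also show that each gate has only $O(N)$ possible sets, over all tours together.

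Comparing two inputs along a path of the circuit goes back to Karchmer and Wigderson~\cite{KW90}. The final counting step is in the spirit of~\cite{JS82}.

\paragraph{Organization.}
Section~\ref{sec:prel} contains the definitions and Section~\ref{sec:dec} the decomposition lemma. Sections~\ref{sec:tsp}--\ref{sec:upper} prove Theorems~\ref{thm:tsp}--\ref{thm:upper}, in that order. Section~\ref{sec:con} discusses what remains open.

\section{Preliminaries}\label{sec:prel}

We write $[n]=\{1,\dots,n\}$. For a vector $y$ and a set $X$ of coordinates, $y(X)=\sum_{i\in X}y_i$. The $i$-th unit vector is $\mathbf 1_i$.

\paragraph{Treewidth and pathwidth.}
A \emph{tree decomposition} of a graph assigns a \emph{bag} of vertices to each node of a tree. Every edge must lie inside some bag, and the bags containing any given vertex must form a nonempty subtree. The \emph{width} is the largest bag size minus one. The \emph{treewidth} is the least possible width, and the \emph{pathwidth} is the least possible width when the tree is a path.

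\subsection{Covering problems}

A \emph{covering problem} consists of a finite set $E$ of \emph{items}, a nonempty family of \emph{feasible solutions} $S\subseteq E$, a \emph{universe} $U$ of size $n\ge2$, and a set $U_e\subseteq U$ for each item $e$. We require $\bigcup_{e\in S}U_e=U$ for every feasible $S$. Not every cover has to be feasible. For weights $w\in\mathbb{R}_{\ge0}^E$, put
\[
\OPT(w)=\min_{S\text{ feasible}}\ \sum_{e\in S}w_e .
\]
The universe does not affect this function. It is chosen for the analysis.

A feasible solution $S$ is \emph{exact} if the sets $U_e$, $e\in S$, are pairwise disjoint. An exact solution $S$ \emph{respects} a set $D\subseteq U$ if each $U_e$, $e\in S$, is contained in $D$ or disjoint from $D$. The sets respected by $S$ are closed under union, intersection and complement. We say that $S$ respects a pair $(A,B)$ if it respects both $A$ and $B$.

A \emph{notion of largeness} declares each subset of $U$ \emph{large} or \emph{small}, so that $U$ is large, $\emptyset$ is small, and supersets of large sets are large. A pair $(A,B)$ is \emph{balanced} if $A$ and $B$ are small and $A\cup B$ is large.

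\subsection{Monotone circuits}

A \emph{monotone circuit} is a directed acyclic graph. Each source is labeled by a variable $w_e$ or by a real constant. Every other node is a \emph{gate}. A gate has two \emph{children}, not necessarily distinct, and is labeled by a function $\mathbb{R}^2\to\mathbb{R}$ that is nondecreasing in both arguments. One gate is the output. The \emph{depth} is the largest number of gates on a directed path.

We write $g(w)$ for the value of node $g$ on input $w$, and $\Gamma(w)$ for the output of the circuit $\Gamma$. Each $g(w)$ is nondecreasing in $w$. A \emph{tropical circuit} has only $\min$ and $+$ gates. A \emph{monotone Boolean circuit} has inputs and constants in $\{0,1\}$ and only $\wedge$ and $\vee$ gates.

Let $T$ be a positive integer. A circuit $\Gamma$ \emph{separates} a covering problem \emph{at $T$} if
\[
\Gamma(w)<\Gamma(w')\quad\text{for all } w,w'\in\{0,1,\dots,2T\}^E\text{ with }\OPT(w)\le T<\OPT(w').
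\]
A circuit calculating $\OPT$ separates at every $T$. A circuit that outputs the indicator of $\OPT(w)>T$ on $\{0,\dots,2T\}^E$ separates at $T$.

\section{The decomposition lemma}\label{sec:dec}

All our lower bounds follow from the next lemma. It plays the role that the decomposition into balanced rectangles plays for tropical circuits~\cite{Juk23,KN25}.

\begin{lemma}\label{lem:dec}
Consider a covering problem with a universe of size $n$. Suppose that a monotone circuit with $s$ gates and depth $d$ separates it at some
\[
T\ge(24sn^2)^{10nd}.
\]
Let $\cF$ be a nonempty family of exact solutions. Fix a notion of largeness in which $U_e$ is small whenever $e\in S\in\cF$. Then there is a list of at most $s(n+1)^2$ balanced pairs such that at least half of the solutions in $\cF$ respect some pair on the list.
\end{lemma}

A circuit calculating $\OPT$ always satisfies the hypothesis, whatever its depth. For the proof, put
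\[
K=24sn^2\qquad\text{and}\qquad L=8nd .
\]
Then $T\ge K^{L+2}\ge nK^{L+1}$.

\subsection{Sensitive sets}

For $y\in\mathbb{Z}_{\ge0}^U$ and $S\in\cF$, define two weight vectors by
\[
w[y]_e=y(U_e),\qquad
w[y,S]_e=\begin{cases}y(U_e)&\text{if }e\in S,\\ 2T&\text{otherwise.}\end{cases}
\]
Let $Y=\{y\in\mathbb{Z}_{\ge0}^U: y(U)=T\}$. For $y\in Y$, $S\in\cF$, a node $g$ and a \emph{scale} $\ell\in\{0,\dots,L\}$, define the \emph{sensitive set}
\begin{equation}\label{eq:D}
D_g^\ell=D_g^\ell(y,S)=\bigl\{\,i\in U:\ g(w[y+K^\ell\mathbf 1_i])>g(w[y,S])\,\bigr\}.
\end{equation}
Since $K^L\le T$, all weights appearing here lie in $\{0,\dots,2T\}$.

\begin{claim}\label{clm:basic}
For all $y\in Y$ and $S\in\cF$:
\begin{enumerate}
\item $D_g^\ell\subseteq D_g^{\ell+1}$ for $\ell<L$;
\item if $g$ is a gate with children $g'$ and $g''$, then $D_g^\ell\subseteq D_{g'}^\ell\cup D_{g''}^\ell$;
\item if $g$ is a source, then $D_g^\ell$ is small;
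\item if $g$ is the output, then $D_g^\ell=U$.
\end{enumerate}
\end{claim}

\begin{proof}
Part 1 holds because $g(w[y'])$ is nondecreasing in $y'$.

For part 2, suppose that $i$ belongs to neither child's set. Then neither child has a larger value on $w[y+K^\ell\mathbf 1_i]$ than on $w[y,S]$. The gate is nondecreasing, so the same is true of $g$.

For part 3, the set of a variable $w_e$ with $e\in S$ is $U_e$. The set of any other variable, and of any constant, is empty.

For part 4, exactness of $S$ gives $\OPT(w[y,S])\le y(U)=T$. Every feasible solution covers $U$, so $\OPT(w[y+K^\ell\mathbf 1_i])\ge T+K^\ell$. Now use that the circuit separates at $T$.
\end{proof}

The key step is that, for random $y$, sensitivity to one element of an item of $S$ spreads to the whole item at the next scale.

\begin{claim}\label{clm:spread}
Fix $S\in\cF$, a node $g$, a scale $\ell<L$, an item $e\in S$ and distinct $i,j\in U_e$. For $y$ uniform in $Y$,
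\[
\Pr\bigl[\,i\in D_g^\ell\ \text{ and }\ j\notin D_g^{\ell+1}\,\bigr]\le \frac3K .
\]
\end{claim}

\begin{proof}
Put $\Delta=K^\ell$ and condition on all coordinates of $y$ except $y_i$ and $y_j$. Then $m=y_i+y_j$ is fixed, and $y_i$ is uniform in $\{0,\dots,m\}$. The item $e$ contains both $i$ and $j$, and no other item of $S$ contains either. So $w[y,S]$ is fixed, and so is $\theta=g(w[y,S])$.

Let $h(a,b)=g(w[y'])$, where $y'_i=a$, $y'_j=b$, and the other coordinates of $y'$ are the fixed ones. The function $h$ is nondecreasing in both arguments. The event in the claim occurs exactly when $a=y_i$ is \emph{bad}, meaning that
\[
h(a+\Delta,\ m-a)\ >\ \theta\ \ge\ h(a,\ m-a+K\Delta).
\]
Suppose that $a'$ and $a$ are both bad and $\Delta\le a-a'\le K\Delta$. Then $a'+\Delta\le a$ and $m-a'\le m-a+K\Delta$. Hence
\[
\theta<h(a'+\Delta,\ m-a')\le h(a,\ m-a+K\Delta)\le\theta,
\]
a contradiction. So among any $K\Delta$ consecutive integers the bad ones differ by less than $\Delta$, and there are at most $\Delta$ of them.

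If $m\ge K\Delta$, then $\{0,\dots,m\}$ is covered by at most $2(m+1)/(K\Delta)$ such intervals. The conditional probability that $y_i$ is bad is then at most $2/K$.

It remains to bound the unconditional probability that $m<K\Delta$. The number of $y\in Y$ with $y_i=a$ is $\binom{T-a+n-2}{n-2}$, which is nonincreasing in $a$. Hence
\[
\Pr[y_i=a]\le\Pr[y_i=0]=\frac{n-1}{T+n-1}\le\frac nT .
\]
It follows that $\Pr[m<K\Delta]\le\Pr[y_i<K\Delta]\le nK^L/T\le1/K$.
\end{proof}

\subsection{Choosing a scale}

Fix $y$ and $S$. Call a scale $\ell<L$ \emph{stable} if some gate has children $g',g''$ such that
\[
(D_{g'}^\ell,D_{g''}^\ell)\text{ is balanced},\qquad D_{g'}^\ell=D_{g'}^{\ell+1},\qquad D_{g''}^\ell=D_{g''}^{\ell+1}.
\]

\begin{claim}\label{clm:stable}
For all $y\in Y$ and $S\in\cF$, at most $2nd$ of the scales $0,\dots,L-1$ are not stable.
\end{claim}

\begin{proof}
Place a token on the output and process $\ell=0,1,\dots,L-1$ in turn. At scale $\ell$, keep moving the token to a child whose sensitive set at scale $\ell$ is large, for as long as there is such a child. Let $g_\ell$ be the node where it stops.

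By parts 1 and 4 of Claim~\ref{clm:basic}, the token is always on a node whose set at the current scale is large. By part 3, $g_\ell$ is a gate. The sets of its two children are small, and by part 2 their union is large. So $\ell$ is stable unless the set of a child of $g_\ell$ changes between scales $\ell$ and $\ell+1$.

All the gates $g_\ell$ lie on one directed path, so together they have at most $2d$ children. By part 1, the set of each child changes at most $n$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Choose $S\in\cF$, $y\in Y$ and $\ell\in\{0,\dots,L-1\}$ uniformly and independently. By Claim~\ref{clm:stable}, the scale $\ell$ is stable with probability at least $3/4$.

At most $2s$ nodes are children of gates, and there are fewer than $n^2$ ordered pairs $(i,j)$. By Claim~\ref{clm:spread} and a union bound, the following holds with probability at least $1-6sn^2/K=3/4$:
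\begin{equation}\label{eq:spread}
U_e\cap D_g^\ell\ne\emptyset\ \Longrightarrow\ U_e\subseteq D_g^{\ell+1}
\qquad\text{for all } e\in S\text{ and all children } g\text{ of gates.}
\end{equation}
So both events occur with probability at least $1/2$. Fix $y$ and $\ell$ such that both occur for at least half of the solutions $S\in\cF$.

For such an $S$, let $g',g''$ be the children that witness stability. Their sets are the same at scales $\ell$ and $\ell+1$. Therefore \eqref{eq:spread} says that $S$ respects the balanced pair $(D_{g'}^\ell,D_{g''}^\ell)$.

It remains to count these pairs. With $y$ and $\ell$ fixed, the map $i\mapsto g(w[y+K^\ell\mathbf 1_i])$ does not depend on $S$. The solution $S$ enters \eqref{eq:D} only through the threshold $g(w[y,S])$. As $S$ varies, the sets $D_g^\ell(y,S)$ therefore form a chain, which has at most $n+1$ members. So each gate contributes at most $(n+1)^2$ pairs.
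\end{proof}

\section{Traveling salesperson problem}\label{sec:tsp}

\subsection{Directed graphs}

Let $N\ge3$ and $U=\{v^+,v^-: v\in[N]\}$. The items are the arcs, and $U_{(u,v)}=\{u^+,v^-\}$. Every permutation covers each element of $U$ exactly once, so both $DTSP_N$ and $AP_N$ are covering problems. In both, the family $\cF$ of all $(N-1)!$ directed Hamiltonian cycles consists of exact solutions. Call a set large if it has more than $N$ elements. Every $U_e$ is then small.

\begin{claim}\label{clm:count}
A balanced pair is respected by at most $\lceil N/2\rceil!\,\lfloor N/2\rfloor!$ members of $\cF$.
\end{claim}

\begin{proof}
Let $(A,B)$ be a balanced pair that some tour respects. The sets $A$, $B\setminus A$ and $U\setminus(A\cup B)$ partition $U$, and each has at most $N$ elements. Inside each part, a tour respecting $(A,B)$ matches the elements $u^+$ bijectively to the elements $v^-$. So the parts have sizes $2n_1,2n_2,2n_3$, where
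\[
\lfloor N/2\rfloor\ge n_1\ge n_2\ge n_3\qquad\text{and}\qquad n_1+n_2+n_3=N
\]
after reordering. At most $n_1!\,n_2!\,n_3!$ tours respect the pair.

Moving one unit from a positive number to a number at least as large does not decrease the product of their factorials. Move units from $n_3$ to $n_1$ until $n_1=\lceil N/2\rceil$. This is possible because $n_1+n_3\ge\lceil N/2\rceil$. Then move the rest of $n_3$ to $n_2$, which gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
Let the circuit have $s$ gates and depth $d$. We may assume $s\le2^N$. With $n=2N$ we then have $(24sn^2)^{10nd}\le2^{cdN^2}$ for an absolute constant $c$. So Lemma~\ref{lem:dec} applies under either hypothesis of the theorem. Together with Claim~\ref{clm:count} it gives
\[
s\,(2N+1)^2\,\lceil N/2\rceil!\,\lfloor N/2\rfloor!\ \ge\ \frac{(N-1)!}{2}.
\]
Hence
\[
s\ \ge\ \frac{1}{2N(2N+1)^2}\binom{N}{\lfloor N/2\rfloor}\ =\ \Omega\!\left(\frac{2^N}{N^{3.5}}\right).\qedhere
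\]
\end{proof}

\subsection{Undirected graphs}

For undirected graphs the same argument loses a factor of two in the exponent.

\begin{prop}\label{prop:undirected}
Every monotone circuit calculating the minimum weight of a Hamiltonian cycle in the undirected complete graph on $2N$ vertices has $\Omega(2^N/N^{3.5})$ gates.
\end{prop}

\begin{proof}
Use the set $U$ above as the vertex set. Put $U_e=\emptyset$ for the edges $e=\{v^+,v^-\}$, and $U_e=e$ for all other edges. A Hamiltonian cycle has an edge of the second kind at every vertex, so this is a covering problem.

Each directed tour on $[N]$ gives an exact solution, which consists of all edges $\{v^+,v^-\}$ and the edge $\{u^+,v^-\}$ for each arc $(u,v)$ of the tour. This solution respects the same sets as the directed tour. So the proof of Theorem~\ref{thm:tsp} applies unchanged.
\end{proof}

\section{Dominating set}\label{sec:ds}

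Fix $k\ge3$ and $b\in\{2,3\}$. We build a graph $G_{k,b}$ with $b$ \emph{branches}. As in the Independent Set construction of~\cite{KN25}, a branch consists of $k$ paths, every two of which meet in a gadget.

Fix a linear order on the two-element subsets of $[k]$. For each branch $j\in[b]$ and each such subset $P$ there is a \emph{box} $(j,P)$. For $i\in[k]$, the \emph{leg} $(i,j)$ is the ordered sequence of the $k-1$ boxes $(j,P)$ with $i\in P$. We call $i$ the \emph{index} of this leg. Each box lies on two legs, and any two legs of one branch share a box. The vertices are as follows.
\begin{itemize}
\item \emph{Ports.} For each $i\in[k]$, a \emph{central port} is attached to the first boxes of the $b$ legs of index $i$. For every two consecutive boxes of a leg, an \emph{inner port} is attached to both. A port has the index of its legs. On each of its two legs, a box thus has an \emph{entry port} before it and, unless it is the last box of that leg, an \emph{exit port} after it.
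\item \emph{Links.} There is a vertex $z_{p,X}$ for each port $p$ and each box $X$ attached to $p$.
\item \emph{Guards and selectors.} Each box $X$ has one guard $u_X$ and nine selectors, one for each assignment of values in $\{0,1,2\}$ to the two legs through $X$.
\end{itemize}
The guard and the selectors of a box form a clique. Each port $p$ is adjacent to its links $z_{p,X}$. Finally, consider a selector of $X$ and a leg through $X$ to which it assigns the value $a$.
\begin{itemize}
\item If $a\ne0$, the selector is adjacent to $z_{p,X}$ for each port $p$ of $X$ on this leg.
\item If $a=1$, it is also adjacent to the entry port of $X$ on this leg.
\item If $a=2$, it is also adjacent to the exit port of $X$ on this leg, if there is one.
\end{itemize}

The graph has $O(k^2)$ vertices. To decompose it, start with the bag of all central ports and sweep each branch box by box, keeping at most one current port per index. The bag of a box holds the current ports, the at most $14$ vertices that are its guard, selectors and links, and its at most two exit ports. After the box, its exit ports replace its entry ports. This gives a tree decomposition of width at most $k+15$, which is a path decomposition when $b=2$. Theorem~\ref{thm:ds} therefore follows from the next lemma, applied with $k-15$ in place of $k$. Bounded values of $k$ are trivial.

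\begin{lemma}\label{lem:ds}
Every monotone circuit calculating $DS_{G_{k,b}}$ has $\Omega((b+1)^k/k^4)$ gates.
\end{lemma}

Let $U$ be the set of all ports, links and guards. The items are the vertices, and $U_v$ is the intersection of the closed neighborhood of $v$ with $U$. Every dominating set covers $U$, so this is a covering problem.

A map $\rho:[k]\to\{0,\dots,b\}$ gives the leg $(i,j)$ the \emph{value} $0$ if $\rho(i)=0$, the value $1$ if $\rho(i)=j$, and the value $2$ otherwise. The values of any two legs of index $i$ determine $\rho(i)$. For $b=2$ a single value suffices.

Let $S_\rho$ consist of all ports whose index $i$ has $\rho(i)=0$, together with the selector of each box that agrees with the values of its two legs. All selectors are dominated by $S_\rho$, and each element of $U$ is covered exactly once:
\begin{itemize}
\item A guard is covered by the chosen selector of its box.
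\item If $p$ has index $i$ and $\rho(i)=0$, then $p$ and its links are covered by $p$.
\item If $p$ has index $i$ and $\rho(i)\ne0$, then $z_{p,X}$ is covered by the chosen selector of $X$. An inner port $p$ is covered from the later box if its leg has value $1$, and from the earlier box if the value is $2$. A central port $p$ is covered from the first box of the leg $(i,\rho(i))$.
\end{itemize}
So the sets $S_\rho$ form a family $\cF$ of $(b+1)^k$ exact solutions.

A set $D\subseteq U$ \emph{owns} a branch if it contains all guards of some leg of that branch. Call $D$ large if it owns at least two branches. Each $U_v$ contains at most one guard, while each leg has at least two, so each $U_v$ is small. We say that $D$ \emph{determines} a leg if the leg has the same value in all solutions $S_\rho$ that respect $D$.

\begin{claim}\label{clm:port}
Let $p$ be a port of a box $X$ on a leg $\lambda$. Suppose that $D$ separates $u_X$ from the guards of all other boxes attached to $p$. Then $D$ determines $\lambda$.
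\end{claim}

\begin{proof}
After complementing $D$ if necessary, $u_X$ is in $D$ and the other guards are not. Let $X'$ be another box attached to $p$, and let $S_\rho$ respect $D$.

If $\lambda$ has value $0$, then $z_{p,X}$ and $z_{p,X'}$ are both covered by $p$, so they lie on the same side of $D$. Otherwise each of these links is covered together with the guard of its box, so they lie on different sides. In the latter case, $p\in D$ holds exactly when $p$ is covered from $X$. This distinguishes value $1$ from value $2$.
\end{proof}

Call a leg \emph{split} if it has guards both inside and outside $D$. Claim~\ref{clm:port}, applied at an inner port, shows that $D$ determines every split leg.

\begin{claim}\label{clm:leg}
If a small set $D$ contains a guard of a leg $\lambda$, then $D$ determines $\lambda$.
\end{claim}

\begin{proof}
We may assume that $\lambda$ is not split, so $D$ contains all its guards. Since $D$ is small, it owns no other branch. Hence every other leg with the same index as $\lambda$ is split or has no guard in $D$. If none of them has a guard in $D$, apply Claim~\ref{clm:port} at the central port.

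Otherwise one of them, say $\lambda'$, is split and hence determined. For $b=2$ this determines $\lambda$. For $b=3$, let $\lambda''$ be the third leg. It suffices to determine a second leg besides $\lambda'$. If $\lambda''$ is split, we are done. If not, the first guard of $\lambda$ is in $D$ and the first guard of $\lambda''$ is not. One of these two guards is then alone on its side among the three first guards. Claim~\ref{clm:port} at the central port determines its leg.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Let $(A,B)$ be balanced, so that $A\cup B$ owns two branches. Any two legs of a branch share a box. Hence every leg of these two branches has a guard in $A$ or in $B$, and by Claim~\ref{clm:leg} it is determined by $A$ or by $B$. This fixes two legs of each index, so at most one solution $S_\rho$ respects $(A,B)$.

Lemma~\ref{lem:dec} now gives $s(|U|+1)^2\ge(b+1)^k/2$, where $s$ is the number of gates. Since $|U|=O(k^2)$, the lemma follows.
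\end{proof}

\section{Set partition}\label{sec:sim}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
This is the covering problem whose items are the given sets and whose feasible solutions are all partitions of $U$ into items. Call $R\subseteq U$ \emph{admissible} if some solution respects it. For admissible $R$, let $f_R$ be the minimum weight of a partition of $R$ into items. Thus $f_\emptyset=0$ and $f_U=\OPT$. Every partition of an admissible set $R$ extends to a solution, because $U\setminus R$ has a partition too.

Fix an admissible $R\ne\emptyset$, and call $D$ large if $|D\cap R|>|R|/2$. Let $\cF$ be the family of solutions that respect $R$ and whose items are all small. Apply Lemma~\ref{lem:dec} repeatedly, each time to the members of $\cF$ that respect no pair found so far. Since $|\cF|\le2^m$, no member is left after $m+1$ rounds. Discard the pairs that no member of $\cF$ respects. At most $s(m+1)(n+1)^2$ pairs remain.

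Each remaining pair $(A,B)$ partitions $R$ into the sets
\[
R_1=R\cap A,\qquad R_2=(R\cap B)\setminus A,\qquad R_3=R\setminus(A\cup B).
\]
These sets are admissible and have size at most $|R|/2$. We claim that $f_R$ is the minimum of the following terms:
\begin{itemize}
\item $f_{R_1}+f_{R_2}+f_{R_3}$, for each remaining pair;
\item $w_e+f_{R\setminus U_e}$, for each item $e$ with $|U_e|>|R|/2$ that occurs in some partition of $R$.
\end{itemize}
Each term is the weight of a partition of $R$, so it is at least $f_R$. Conversely, an optimal partition of $R$ either contains an item with more than $|R|/2$ elements or extends to a member of $\cF$. In both cases some term is at most $f_R$.

Thus $f_R$ is a minimum of $(smn)^{O(1)}$ sums of at most three terms, and the sets appearing in them have size at most $|R|/2$. Unfolding this recursion from $R=U$ takes at most $\log_2n+1$ levels. The result is a tropical circuit of size $(smn)^{O(\log n)}$.
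\end{proof}

\section{Unweighted matching}\label{sec:upper}

\subsection{Sharing copies of a circuit}

Suppose that the positive and the negative inputs of a Boolean function each fall into $2^m$ classes. Suppose also that one circuit $C$ can separate any positive class from any negative class when it is told their names. The obvious way to remove the names uses $4^m$ copies of $C$. We show that roughly $2^m$ copies suffice.

The proof groups pairs of lattice points by midpoint and distance. This device goes back to Behrend~\cite{Beh46}, and a closely related one underlies the decompositions into induced matchings of Alon, Moitra and Sudakov~\cite{AMS12}. Our groups only have to be induced among the pairs not yet processed, in the spirit of the ordered Ruzsa--Szemer\'edi graphs of Behnezhad and Ghafari~\cite{BG24}.

\begin{lemma}\label{lem:mass}
Let $\cA_i$ and $\cB_j$, for $i,j\in\{0,1\}^m$, be sets of Boolean inputs. Let $C$ be a monotone Boolean circuit of size $c\ge1$ that reads an input $z$, the \emph{control bits} $i,j$, and the negations of the control bits. Suppose that on control $(i,j)$ it accepts every $z\in\cA_i$ and rejects every $z\in\cB_j$. Then for every $\varepsilon>0$, some monotone Boolean circuit of size $O_\varepsilon(2^{(1+\varepsilon)m}c)$ reads only $z$, accepts $\bigcup_i\cA_i$, and rejects $\bigcup_j\cB_j$.
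\end{lemma}

\begin{proof}
Let $r=\lceil4/\varepsilon\rceil$ and $h=r^2$. After adding dummy control bits, we may assume that $h$ divides $m$. We describe a round that removes the first $h$ bits of both indices.

Write the indices as $(p,\alpha)$ and $(q,\beta)$, and view $p,q$ as points of $\{0,\dots,2^r-1\}^r$. The bits of $\alpha,\beta$ and their negations remain inputs. For every pair $(p,q)$ we construct a node $g_{p,q}$ that, on control $(\alpha,\beta)$, accepts $\cA_{p,\alpha}$ and rejects $\cB_{q,\beta}$. Then $\bigvee_p\bigwedge_q g_{p,q}$ satisfies the hypothesis of the lemma for the sets $\bigcup_p\cA_{p,\alpha}$ and $\bigcup_q\cB_{q,\beta}$, whose indices have $m-h$ bits.

Group the pairs $(p,q)$ according to $p+q$ and the Euclidean distance $\|p-q\|$. There are at most $(2^{r+1})^r\cdot r4^r\le2^{h+4r}$ groups. Let $(p,q)$ and $(p',q')$ be distinct pairs in one group. Then $p-q$ and $p'-q'$ are distinct vectors of equal length, and their average is $p-q'$. By strict convexity,
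\begin{equation}\label{eq:behrend}
\|p-q'\|<\|p-q\|.
\end{equation}

Process the groups in order of increasing distance. For each pair $(p,q)$ of the current group, let
\[
\sigma_{p,q}=\bigwedge_{(p',q')\ne(p,q)\text{ in the group}}g_{p,q'} ,
\]
where an empty conjunction is $1$. By \eqref{eq:behrend}, these nodes $g_{p,q'}$ already exist.

Now add \emph{one} copy of $C$ for the whole group. It has $4h$ control wires for $p$, $q$ and their negations. Feed each of these wires with the disjunction of $\sigma_{p,q}$ over the pairs $(p,q)$ of the group whose encoding has a $1$ on that wire. The output of this copy serves as $g_{p,q}$ for every pair in the group. We check that this is correct.
\begin{itemize}
\item If $z\in\cA_{p,\alpha}$, then $\sigma_{p,q}=1$. So the wires are coordinatewise at least the encoding of $(p,q)$. By monotonicity, the copy accepts.
\item If $z\in\cB_{q,\beta}$, then $\sigma_{p',q'}=0$ for every other pair $(p',q')$ of the group, because this conjunction contains $g_{p',q}$. So the wires are coordinatewise at most the encoding of $(p,q)$. By monotonicity, the copy rejects.
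\end{itemize}
A round therefore turns a circuit of size $c$ into one of size at most $2^{h+4r}c+O_r(1)$. After $m/h$ rounds the size is $O_r(2^{(1+4/r)m}c)$.
\end{proof}

\subsection{The circuit}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
After adding at most three isolated edges, we may assume that $4$ divides $N$. Put $m=N/2$. Split the left side into sets $L_0,L_1,L_2$ of sizes $N/2,N/4,N/4$, and let $R$ be the right side. Write $\mathrm{Nb}(Z)$ for the neighborhood of a set $Z$ of left vertices.

Fix a linear map $\Lambda:\mathbb F_2^m\to\mathbb F_2^R$, and let $X_i\subseteq R$ be the support of $\Lambda(i)$. Identify each $j\in\{0,1\}^m$ with a subset $Z_0\subseteq L_0$. Define:
\begin{itemize}
\item $\cA_i$ is the set of graphs with a perfect matching that sends $L_1$ into $X_i$ and $L_2$ into $R\setminus X_i$;
\item $\cB_{Z_0}$ is the set of graphs with a set $Z$ of left vertices such that $|\mathrm{Nb}(Z)|<|Z|$ and $Z\cap L_0=Z_0$.
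\end{itemize}
Let $C$ accept if there is $t\in\{0,\dots,m\}$ such that
\begin{align*}
|\mathrm{Nb}(Z_0\cup Z_1)\cap X_i|&\ge t+|Z_1| &&\text{for all }Z_1\subseteq L_1,\\
|\mathrm{Nb}(Z_0\cup Z_2)\setminus X_i|&\ge |Z_0|-t+|Z_2| &&\text{for all }Z_2\subseteq L_2 .
\end{align*}
A graph in $\cA_i$ is accepted: take $t$ to be the number of vertices of $Z_0$ that are matched into $X_i$. A graph in $\cB_{Z_0}$ is rejected. Otherwise, adding the two inequalities for $Z_1=Z\cap L_1$ and $Z_2=Z\cap L_2$ would give $|\mathrm{Nb}(Z)|\ge|Z|$.

By De Morgan's laws, the bits of $X_i$ and their negations have polynomial-size monotone circuits in the control bits and their negations. After substituting $|Z_0|=m-|L_0\setminus Z_0|$, each inequality is a threshold function of $O(N)$ bits that have polynomial-size monotone circuits. Threshold functions have polynomial-size monotone circuits as well. So $C$ is a monotone Boolean circuit of size $2^{N/4}N^{O(1)}$.

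Lemma~\ref{lem:mass} gives a circuit $C_\Lambda$ of size $2^{(3/4+\varepsilon/2)N}N^{O(1)}$ that accepts $\bigcup_i\cA_i$. By Hall's theorem, it rejects every graph without a perfect matching.

Consider a graph with a perfect matching, and let $W\subseteq R$ be the set of the $m$ vertices matched to $L_1\cup L_2$. If $\Lambda$ followed by the projection to $W$ is bijective, then the graph lies in some $\cA_i$. For a uniformly random $\Lambda$ this has probability $\prod_{a=1}^m(1-2^{-a})>1/4$. Since $2^N(3/4)^{3N}<1$, there are $3N$ maps such that for every $W$ at least one of them works.

The disjunction of the corresponding circuits $C_\Lambda$ decides perfect matching. As $2^{3/4}<1.682$, a small enough $\varepsilon$ gives the stated size.
\end{proof}

\section{Conclusion}\label{sec:con}

We have determined the monotone circuit complexity of directed TSP and of the assignment problem up to polynomial factors. We have done the same for Dominating Set in terms of pathwidth and of treewidth. Three gaps remain.

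First, the proof needs large weights. This costs nothing when one circuit must work for all weights, as in pure dynamic programming. In the finite version of Theorem~\ref{thm:tsp}, however, the number of bits is larger than the depth. So the theorem does not exclude a monotone scaling algorithm whose depth grows with the bit length. It also says nothing about unweighted Hamiltonicity. In view of Theorem~\ref{thm:upper}, we ask whether Hamiltonicity has monotone Boolean circuits of size $(2-\varepsilon)^N$.

Second, for undirected TSP on an even number $N$ of cities, Proposition~\ref{prop:undirected} gives only $2^{N/2}/N^{O(1)}$. We do not know the right base. Our hard inputs use only degree constraints, and a better bound may have to use subtour constraints as well.

Third, we do not know whether the simulation in Theorem~\ref{thm:sim} can be made polynomial. If it can, then $\min$ and $+$ are, up to a polynomial, as powerful as all monotone operations together on every set partition problem.

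\end{document}
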